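\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}\newcommand{\G}{\mathcal G}\newcommand{\C}{\mathcal C}
\newcommand{\dd}{\mathfrak d}\newcommand{\DD}{\mathfrak D}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Non-attractive zero-range processes with particle destruction]{Non-attractive asymmetric zero-range processes with general particle destruction in every dimension}
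\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study asymmetric zero-range processes on $\Z^d$, $d\ge1$, in which particles are destroyed at site-dependent rates. The jump rate need not be monotone: we assume that it increases at large occupation numbers and that the flux is convex or concave. For any bounded initial profile and any destruction field of total strength $O(N^{d-1})$, we prove that the empirical density follows a deterministic monotone scheme at all hyperbolic times, shocks included. No stirring is added. When particles are destroyed on a hyperplane at a rate of order $N^\beta$, the limit is an entropy solution with a flux condition depending on the sign of $\beta$. For $d=1$ this is the limit found by Erignoux, Simon and Zhao for attractive processes.
\end{abstract}
\maketitle

\section{Introduction}

Under hyperbolic scaling, the density of an asymmetric particle system is expected to solve a scalar conservation law. Once shocks have formed, weak solutions are no longer unique, and one has to show that the particles select the \emph{entropy solution} \cite{Kr}. Destroying particles adds a second difficulty, because a mechanism acting on a small set of sites can create discontinuities by itself.

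Rezakhanlou \cite{Re} proved the hydrodynamic limit for \emph{attractive} systems on $\Z^d$, which for zero-range processes means that the jump rate $g$ is non-decreasing. Landim \cite{La} treated a slow site, and Bahadoran \cite{Ba} open boundaries. The closest work to ours is that of Erignoux, Simon and Zhao \cite{ESZ}. They considered attractive zero-range processes on $\Z$ with destruction at the origin at rate $\alpha N^\beta g(\omega_0)$, and found three regimes according to the sign of $\beta$. These proofs rest on monotone couplings, as do recent ones such as \cite{SSS}. Without attractiveness, Yau's method \cite{Ya} stops at the first shock, and the compensated compactness method of Fritz and T\'oth \cite{Fr,FT} requires a strong additional stirring. Removing attractiveness from the model with destruction is left open in \cite{ESZ}.

In this article the system lives on $\Z^d$ and evolves as follows:
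\begin{itemize}
\item (\emph{bulk dynamics}) a particle jumps from $z$ to a neighbour $z+e$ at rate $p(e)g(\omega_z)$;
\item (\emph{destruction}) a particle is removed from $z$ at rate $\kappa_N(z)g(\omega_z)$.
\end{itemize}
We replace attractiveness by two conditions: $g$ increases at large occupation numbers, and the flux is convex or concave. We then prove two results. Theorem \ref{main} allows any field $\kappa_N$ with $\sum_z\min(\kappa_N(z),1)=O(N^{d-1})$ on macroscopic boxes, with no assumption on its geometry or on the size of individual rates. It states that the particle density is asymptotic to the solution of an explicit monotone scheme. Theorem \ref{plane} identifies the limit for destruction on a hyperplane at rate $\alpha N^\beta$:
\begin{enumerate}[(i)]
\item if $\beta<0$, the whole incoming flux crosses the hyperplane;
\item if $\beta=0$, an explicit fraction of it does;
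\item if $\beta>0$, none of it does.
\end{enumerate}

Without a monotone coupling, the only entropy available is the thermodynamic one. For a convex conservation law in one dimension a single entropy suffices, as shown by Panov \cite{Pa} and by De Lellis, Otto and Westdickenberg \cite{DOW}; see also \cite{CC}. From \cite{DOW} we take the idea of testing the entropy inequality against a function of the primitive of the solution. From Kosygina \cite{Ko} and from Jensen and Varadhan \cite{Va} we take the use of entropies of marginals, also under a changed law. Three further ingredients are needed.
\begin{itemize}
\item The primitive is replaced by the Green potential of the configuration for the killed random walk. This makes sense in any dimension and for any destruction field.
\item Ordering the sites by decreasing weight gives a local entropy inequality precise enough to hold for all weights in a large class at once.
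\item For $d\ge2$, transverse diffusion produces an error as large as the main term. We remove it by choosing the scale of the weight among many candidates.
\end{itemize}

Section \ref{s2} contains the model and the results. Section \ref{s3} establishes a priori bounds, local equilibrium and the microscopic entropy inequality. Theorem \ref{main} is proved in Section \ref{s4} and Theorem \ref{plane} in Section \ref{s5}. The appendices contain a one-site estimate and an example.

\section{Definitions, notations, and results}\label{s2}

\subsection{Zero-range process with destruction}
Let $p$ be a probability on $\{\pm e_1,\dots,\pm e_d\}$ with $p(e_i)+p(-e_i)>0$ for all $i$. Its drift $\gamma=\sum_ep(e)e$ is assumed to satisfy $\gamma_1>0$. Write
\[
\nabla_eF(z)=F(z+e)-F(z),\qquad \A=\sum_ep(e)\nabla_e,\qquad \A^*=\sum_ep(e)\nabla_{-e}.
\]
Let $g:\N\to\R_+$ satisfy $g(0)=0$, $g(j)>0$ for $j\ge1$, and $|g(j+1)-g(j)|\le a_0$. Let $\kappa=\kappa_N:\Z^d\to\R_+$. With $\one_z$ the configuration having one particle at $z$, the generator is
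\[
\mathcal L_Nf(\omega)=\sum_zg(\omega_z)\Big\{\sum_ep(e)\big[f(\omega-\one_z+\one_{z+e})-f(\omega)\big]+\kappa(z)\big[f(\omega-\one_z)-f(\omega)\big]\Big\}.
\]
The process is constructed as a limit of finite systems; see \cite{An} and Lemma \ref{box}. We assume:
\begin{enumerate}
\item[(H1)] there are $j_0\ge1$ and $\theta_0\in(0,1)$ such that, for $j\ge j_0$,
\[g(j)=\max_{i\le j}g(i)\quad\text{and}\quad g(2j)\ge(1+j^{-\theta_0})g(j);\]
\item[(H2)] for every $L$, $\ \sum_{|z|\le LN}\min(\kappa_N(z),1)=O(N^{d-1})$.
\end{enumerate}

\subsection{Invariant measures}
Let $\phi^*=\lim g\in(0,\infty]$. For $\phi<\phi^*$ let $\bar\nu_\phi(j)=\phi^j/(Z(\phi)g(1)\cdots g(j))$ be the usual probability on $\N$. Its products are invariant when $\kappa=0$. Its mean $R(\phi)$ increases from $0$ to $\infty$. The inverse $\Phi=R^{-1}$, called the flux, is smooth and satisfies $0<\Phi'\le a_0$; see \cite{KL}. Our last assumption is:
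\begin{enumerate}
\item[(H3)] $\Phi$ is convex, in which case we set $s=1$, or concave, in which case we set $s=-1$.
\end{enumerate}

\subsection{The monotone scheme and entropy solutions}
Given $\rho_0^N:\Z^d\to[0,\rho^\star]$, let $\rho^N$ be the bounded solution of
\begin{equation}\label{scheme}
\partial_t\rho^N=(\A^*-\kappa_N)\Phi(\rho^N),\qquad\rho^N(0,\cdot)=\rho_0^N.
\end{equation}
Since $\Phi$ is increasing, this evolution preserves order, contracts $\ell^1$ distances, and stays in $[0,\rho^\star]$.

\begin{definition}\label{def}
Let $\theta\in[0,1]$. A bounded non-negative $\rho\in C(\R_+;L^1_{\rm loc}(\R^d))$ is an entropy solution with transmission $\theta$ and initial datum $\rho_0$ if $\rho(0)=\rho_0$ and
\begin{itemize}
\item for every $r\ge0$, $\ \partial_t|\rho-r|+\gamma\cdot\nabla|\Phi(\rho)-\Phi(r)|\le0$ in distributions on $\{t>0,\ u_1\ne0\}$;
\item $\Phi(\rho)$ has strong $L^1_{\rm loc}$ traces $\phi_\pm$ on $\{u_1=0^\pm\}$, and $\phi_+=\theta\phi_-$.
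\end{itemize}
\end{definition}

For $\theta=1$ this is Kru\v zkov's solution on $\R^d$. For $d=1$ it is Kru\v zkov's solution to the left of the origin, continued to the right with incoming current $\gamma_1\theta\phi_-$, as in \cite{ESZ}.

\subsection{Statements of main results}
Under $\PP$, the process has generator $\mathcal L_N$ and starts from independent Poisson variables with means $\rho_0^N(z)$. Time is not accelerated.

\begin{theorem}[General destruction]\label{main}
Let $d\ge1$ and assume \textup{(H1)--(H3)}. Let $\rho_0^N:\Z^d\to[0,\rho^\star]$ be arbitrary. For every $T>0$, $H\in C_c(\R^d)$ and $\eps>0$,
\[
\lim_{N\to\infty}\PP\Big(\Big|\frac1{N^d}\sum_zH\big(\tfrac zN\big)\big[\omega_z(TN)-\rho^N(TN,z)\big]\Big|>\eps\Big)=0 .
\]
\end{theorem}

\begin{theorem}[Destruction on a hyperplane]\label{plane}
Assume \textup{(H1)} and \textup{(H3)}. Let $\kappa_N(z)=\alpha N^\beta\one\{z_1=0\}$ with $\alpha>0$. Let $\rho_0^N(z)=\rho_0(z/N)$, where $\rho_0\ge0$ is bounded and locally Riemann integrable. Then, for every $T>0$ and $H\in C_c(\R^d)$,
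\[
\frac1{N^d}\sum_zH\big(\tfrac zN\big)\omega_z(TN)\longrightarrow\int H(u)\rho(T,u)\,du\quad\text{in probability},
\]
where $\rho$ is the unique entropy solution with initial datum $\rho_0$ and transmission
\[
\text{\rm(i) }\theta=1\text{ if }\beta<0;\qquad\text{\rm(ii) }\theta=\frac{\gamma_1}{\gamma_1+\alpha}\text{ if }\beta=0;\qquad\text{\rm(iii) }\theta=0\text{ if }\beta>0.
\]
\end{theorem}

\begin{remark}[Examples]
Condition (H2) allows any finite set of sinks on $\Z$, and curved hypersurfaces in $\Z^d$ with arbitrary rates, including ones tangent to the drift. It also allows bulk rates $O(1/N)$, and traps of arbitrary strength with density $O(1/N)$. Condition (H1) holds for rates which eventually equal $j^r$ with $0<r\le1$, or $\log j$. A non-attractive rate satisfying (H1) and (H3) is
\begin{equation}\label{example}
g(j)=\frac{j}{1+hg(j-1)},\qquad h>1.
\end{equation}
Here $g(2)<g(1)$ and $R(\phi)=\phi+h\phi^2$; see Appendix \ref{appB}.
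\end{remark}

\begin{remark}[What is not proved]
We do not treat a flux which is neither convex nor concave. Nor do we treat rates violating (H1), such as decreasing or eventually constant ones, for which our bound on occupation numbers is unavailable. For non-decreasing $g$, $d=1$ and a single sink, the theorem of \cite{ESZ} needs neither (H1) nor (H3), so it is not contained in ours.
\end{remark}

\section{Preliminary results}\label{s3}

Fix $T$ and $H$. After a change of time unit we may assume $\phi^*>1$, and we write $\nu=\bar\nu_1$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$. We set
\[
n_N=\lceil(\log N)^{2/(1-\theta_0)}\rceil,\qquad K=5n_N,
\]
and write $X\lesssim Y$ for $X\le CK^CY$. The letters $C$ and $c$ denote large and small positive constants which may change from line to line. We abbreviate $g_z=g(\omega_z)$.

\subsection{Reduction to a box and occupation numbers}

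\begin{lemma}\label{box}
\textup{(i)} $\E\int_0^tg_z\,dt'\le a_0\rho^\star t$ for all $z$.

\textup{(ii)} Let $B=[-LN,LN]^d\cap\Z^d$ with $L$ large. Deleting the particles outside $B$, initially and whenever they exit, changes the process in $N\operatorname{supp}H$ at time $TN$ with negligible probability. The corresponding change in \eqref{scheme} is negligible there.
\end{lemma}

\begin{proof}
(i) Each particle jumps at rate $g(\omega_z)/\omega_z\le a_0$. Its jumps can therefore be realized as a delayed initial part of those of an independent walk of rate $a_0$. For these walks, the mean number of jumps out of $z$ before time $t$ is at most $a_0\rho^\star t$.

(ii) Use the basic coupling, and let $\Delta_z=\max(|\omega_z-\omega_z'|,j_0)\one\{\omega_z\ne\omega'_z\}$. By (H1), a departure or destruction at $z$ can increase $|\omega_z-\omega'_z|$ only if both occupations are below $j_0$. So it never increases $\Delta_z$. Arrivals in only one copy occur at rate at most $a_0\sum_{y\sim z}\Delta_y$, and add at most $j_0$. Hence $\frac d{dt}\E\Delta_z\le C\sum_{y\sim z}\E\Delta_y$ in $B$, with $C$ independent of $\kappa$. Outside $B$ we have $\E\Delta_y\le C(1+t)$ by (i). It follows that $\E\Delta_z(t)\le C(1+t)e^{Ct-\operatorname{dist}(z,B^c)}$. The absolute difference of two solutions of \eqref{scheme} obeys the same differential inequality.
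\end{proof}

From now on the process and the scheme live in $B$, and functions on $B$ are extended by zero. Let $k=\min(\kappa,1)$ on $B$, $k=1$ on the outer boundary of $B$, and $k=0$ elsewhere. Then
\begin{equation}\label{ksum}
\textstyle\sum_zk(z)\le CN^{d-1}.
\end{equation}

\begin{lemma}\label{occ}
Up to an event of negligible probability, $\omega_z(t)\le K$ for all $z$ and all $t\le4TN$.
\end{lemma}

\begin{proof}
Let $\xi$ be the stationary process without destruction on a torus containing $B$, with fugacity $\phi=g(2n_N)$. By (H1), the ratio $\bar\nu_\phi(j)/\bar\nu_\phi(j-1)=\phi/g(j)$ is at least $1+n_N^{-\theta_0}$ for $j\le n_N$. It is at most $(1+(2n_N)^{-\theta_0})^{-1}$ for $j\ge4n_N$. So the complement of $(n_N/2+1,K-1)$ has negligible $\bar\nu_\phi$-probability. By stationarity, the mean number of jumps before time $4TN$ which take a coordinate of $\xi$ out of $[n_N/2,K]$ is negligible too.

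Initially $\omega\le n_N/2$, up to a negligible event. While $\xi\ge j_0$ everywhere, $\omega_z\le\xi_z$ implies $g(\omega_z)\le g(\xi_z)$. The basic coupling therefore preserves $\omega\le\xi$.
\end{proof}

\subsection{Potentials}
Let $\B=\A^*-\kappa$ on $B$, with zero boundary values, and let $G=(-\B)^{-1}$. Because of the drift, the entries of $G$ are at most $1/\gamma_1$, and its row and column sums are at most $CN$. Define on $\Z^d$
\[
\K F=\A^*F-\one_B\B F .
\]
This equals $\kappa F$ in $B$ and $\sum_ep(e)F(\cdot-e)$ outside, so $\K$ preserves positivity. Treating the cases $\kappa(z)\le1$ and $\kappa(z)>1$ separately, we find
\begin{equation}\label{Kb}
|\K F(z)|\le Ck(z)\Big(\max_{|y-z|\le1}|F(y)|+\|\B F\|_\infty\Big),\qquad\sum_{\Z^d}\K F=-\sum_B\B F.
\end{equation}

The two objects that we compare are
\[
w(t)=G(\rho_0^N-\omega(t)),\qquad U(t)=G(\rho_0^N-\rho^N(t))=\int_0^t\Phi(\rho^N)\,dt'.
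\]
Since $\mathcal L_N\omega=\B g$, the process $w(t,z)-\int_0^tg_z$ is a martingale with bounded jumps. While $\omega\le K$, its predictable quadratic variation grows at rate at most
\[
a_0K\sum_x\Big[\sum_ep(e)\big(G(z,x+e)-G(z,x)\big)^2+\kappa(x)G(z,x)^2\Big]\le2a_0K\,G(z,z).
\]
Put $\ell=N^{0.48}$ and $\tau=N^{0.46}$. Let $\G$ be the event that, up to time $4TN$,
\[
\max\omega\le K,\quad\sum\omega\le CN^d,\quad\|w(0)\|_\infty\le N^{0.6},\quad\Big|w(t',z)-w(t,z)-\int_t^{t'}g_z\Big|\le N^{0.25}
\]
for all $z$ and $0\le t'-t\le\tau$. Lemma \ref{occ} and Bernstein's inequality give $\PP(\G)\to1$.

Fix a smooth probability density $\chi_1$ on $(0,1)$, and put $F^r(t)=\int\chi_1(t')F(t+rt')dt'$. Let $\chi$ be a smooth even probability kernel on $\Z^d$, of scale $\ell$ and supported in $|z|\le\ell$. We write
\[
\bar F=\chi*F,\qquad\av F=\overline{F^\tau},\qquad\varrho=\av\omega,\qquad\iint F=\int_0^{3TN}\sum_zF\,dt .
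\]
On $\G$, for $\tau\le r\le TN$ and $t\le3TN$,
\begin{equation}\label{wt}
\partial_tw^r=g^r+O(N^{-0.2}).
\end{equation}

Let $P_n=e^{n\A^*}$ be the semigroup of the free walk $X_n$ on $\Z^d$, and let $G_b=(1/b-\A^*)^{-1}$.

\begin{lemma}\label{grad}
\textup{(i)} If $|F|\le1$, then $b^{-1}G_bF$ has first differences $O(b^{-1/2})$ and second differences $O(b^{-1}\log b)$, and $|\A^*b^{-1}G_bF|\le2/b$.

\textup{(ii)} If $N^{1/2}\le M\le N$, $0\le F\le N^{10}$ and $|\A^*F|\lesssim1+F/M$ on $\Z^d$, then $|\nabla_eF|\lesssim(F+M)/\sqrt M$ for all $e$.
\end{lemma}

\begin{proof}
Write $X_n=z-\sum_e\mathsf N_ee$ with independent Poisson variables $\mathsf N_e$. If $p(e)>0$, then
\begin{equation}\label{score}
\nabla_{-e}P_nF(z)=E\Big[F(X_n)\Big(\frac{\mathsf N_e}{p(e)n}-1\Big)\Big].
\end{equation}
Thus $\|\nabla P_nF\|_\infty\le Cn^{-1/2}\|F\|_\infty$. Together with $P_n=P_{n/2}^2$ this gives (i).

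For (ii), take $n_0=M/K^{C}$ with $C$ large. Gronwall's lemma gives $P_nF\le C(F+M)$ for $n\le n_0$. Apply $\nabla_{-e}$ to $F=P_{n_0}F-\int_0^{n_0}P_n\A^*F\,dn$. For $n\ge1$, the factor multiplying $F(X_n)$ in \eqref{score} is $\lesssim n^{-1/2}$ outside a negligible event. This gives the bound for all terms except the integral over $n\le1$. That one is $\lesssim1+F(z)/M$, because the hypothesis implies $F(z-e)\le C(F(z)+M)$. The bound shows that $F+M$ is comparable at $z$ and $z-e$, so it also holds for the opposite difference.
\end{proof}

\subsection{Entropy of marginals}
Let $\Lambda=\{z\in B:\kappa(z)\le1\}$. Take an event $A\subset\G$ of positive probability, and put
\[
\Q=\PP(\,\cdot\,|A),\qquad\C=-\log\PP(A).
\]
We also write $\Q[\,\cdot\,]$ for the expectation. Let $\mu=\mu_t$ be the $\Q$-law of $\omega(t)|_\Lambda$. For $\xi\in\N^\Lambda$ set
\[
J_z(\xi)=\Q\big[g_z;\ (\omega(t)-\one_z)|_\Lambda=\xi\big].
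\]
Let $p(e)\tilde J_{z,e}(\xi)dt$ be the $\Q$-mean number of jumps $z\to z+e$ during $dt$ for which $(\omega(t-)-\one_z)|_\Lambda=\xi$. Define $\kappa(z)\tilde J_{z,\dagger}$ in the same way for destructions.

Let $\dd(x,y)=x\log(x/y)-x+y$ and $q(x)=\dd(x,1)$. For measures $J,J'$ on $\N^\Lambda$ and $\Gamma\subset\Lambda$, let $\DD_\Gamma(J|J')$ be the sum of $\dd$ over their marginals on $\Gamma$. By convexity it is non-decreasing in $\Gamma$. Let $H_\Gamma(t)$ be the relative entropy of the $\Gamma$-marginal of $\mu_t$ with respect to $\nu^{\otimes\Gamma}$, and put
\[
\mathfrak c(t)=\sum_{z,e}p(e)\DD_\Lambda(\tilde J_{z,e}|J_z)+\sum_z\kappa(z)\DD_\Lambda(\tilde J_{z,\dagger}|J_z).
\]

\begin{lemma}\label{ent}
We have $\int\mathfrak c\,dt\le\C$. For $\Gamma\subset\Lambda$,
\[
\frac{dH_\Gamma}{dt}\le\sum_{z,e}p(e)\Big\{\nabla_e\one_\Gamma(z)\,\DD_\Gamma(\tilde J_{z,e}|\mu)-\one_\Gamma(z+e)\DD_\Gamma(\tilde J_{z,e}|J_{z+e})\Big\}+\sum_{z\in\Gamma}k(z)+\mathfrak c .
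\]
\end{lemma}

\begin{proof}
Let $\lambda$ be a bounded function of the time, the type of jump and $\xi$. The exponential of $\sum_{\rm jumps}\lambda-\int\sum(\text{rate})(e^\lambda-1)dt$ has $\PP$-mean at most $1$. By Jensen's inequality, the $\Q$-mean of the exponent is at most $\C$. Optimizing over $\lambda$ proves the first claim.

To differentiate the entropy, we may assume that $\mu$ is bounded below on $\{0,\dots,K\}^\Lambda$. Indeed, we can mix in a frozen uniformly distributed configuration with small weight, and let this weight vanish in the time-integrated inequalities. By convexity the extra cost vanishes with it.

Work with marginals on $\Gamma$, and let $f=\mu/\nu^{\otimes\Gamma}$. Since $\nu(j+1)g(j+1)=\nu(j)$, we have $f(\xi+\one_x)/f(\xi)=J_x(\xi)/\mu(\xi)$ for $x\in\Gamma$. Hence the jumps $z\to z+e$ contribute to $dH_\Gamma/dt$ the amount
\[
p(e)\sum_\xi\tilde J_{z,e}\Big[\one_\Gamma(z+e)\log\frac{J_{z+e}}\mu-\one_\Gamma(z)\log\frac{J_z}\mu\Big].
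\]
Now use the identity
\[
\textstyle\sum_\xi\tilde J\log(J/\mu)=\DD_\Gamma(\tilde J|\mu)-\DD_\Gamma(\tilde J|J)+|J|-1,
\]
where $|J|$ is the total mass. The terms $|J|-1$ cancel in the sum over $z$ and $e$, because $p$ is doubly stochastic. By the same identity, destruction at $z\in\Gamma$ contributes at most $\kappa(z)[1+\DD_\Gamma(\tilde J_{z,\dagger}|J_z)]$.
\end{proof}

Put $J_x^\circ=\one_\Lambda(x)J_x$ and $\mathfrak h_{xy}=\sum_\xi(\sqrt{J^\circ_x}-\sqrt{J_y^\circ})^2$.

\begin{lemma}\label{diss}
The quantity $\mathcal D=\int_0^{4TN}\sum_{x\sim y}\mathfrak h_{xy}\,dt$ satisfies $\mathcal D\lesssim N^d+\C$. If $A=\G$, then $\mathcal D\le CN^d\log K$.
\end{lemma}

\begin{proof}
Integrate Lemma \ref{ent} with $\Gamma=\Lambda$. We have $H_\Lambda\ge0$ and $H_\Lambda(0)\le C\sum_z(1+\Q[\omega_z(0)]\log K)$. Since $(\sqrt x-\sqrt y)^2\le\dd(x,y)$, an edge inside $\Lambda$ satisfies
\[
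\mathfrak h_{z,z+e}\le2\DD_\Lambda(\tilde J_{z,e}|J_z)+2\DD_\Lambda(\tilde J_{z,e}|J_{z+e}).
\]
By \eqref{ksum}, at most $CN^{d-1}$ edges join $\Lambda$ to its complement. On such an edge, $\mathfrak h$ is the mean of $g$ at the endpoint in $\Lambda$. For $z\notin\Lambda$ we have $J_z\le a_0K\mu$. Using $x\le\dd(x,y)+2y$, we deduce
\[
\DD_\Lambda(\tilde J_{z,e}|\mu)\le C\log K\,\big(1+\DD_\Lambda(\tilde J_{z,e}|J_z)+\Q[g_z]\big).
\]
Bounding $\omega$ by $K$ gives the first claim. If $A=\G$, then $\Q\le2\PP$, and we use Lemma \ref{box}(i) instead.
\end{proof}

\subsection{Local equilibrium}
Let $\eta(\rho)=H(\bar\nu_{\Phi(\rho)}|\nu)$, so that $\eta'=\log\Phi$. The corresponding entropy flux is $q(\Phi)$. On $[0,K]$ both functions are $\frac12$-H\"older, with constants $\lesssim1$.

Fix a time and a total order on $\Lambda$. Let $\Lambda_z$ be the set of predecessors of $z$, with $\Lambda_z=\Lambda$ if $z\notin\Lambda$. Let $\pi_z$ be the conditional $\Q$-law of $\omega_z$ given $\omega|_{\Lambda_z}$. Write $\pi_z(\omega)$ for its mean and $\pi_z(g)$ for the mean of $g$. For a finite set $Q$, let $\omega^Q$ and $g^Q$ be the averages of $\omega_x$ and $g_x$ over $Q$. Put
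\[
\mathcal E_z(Q)=|\pi_z(\omega)-\omega^Q|+|\pi_z(g)-\Phi(\omega^Q)|+|H(\pi_z|\nu)-\eta(\omega^Q)|+|g^Q-\Phi(\omega^Q)|.
\]

\begin{lemma}\label{LE}
For $Q\subset\Lambda$ and $\mathfrak t(Q)=\max_{x,y\in Q}\|J_x-J_y\|_1$,
\[
\frac1{|Q|}\sum_{z\in Q}\Q[\mathcal E_z(Q)]\lesssim\big(|Q|^{-1/2}+\mathfrak t(Q)\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $\epsilon^2=|Q|^{-1/2}+\mathfrak t(Q)$. We may assume that $\epsilon$ is small. For $x,y\in Q$,
\begin{equation}\label{swap}
\big|\Q[g_xF(\omega-\one_x)]-\Q[g_yF(\omega-\one_y)]\big|\le\mathfrak t(Q)\|F\|_\infty .
\end{equation}
Taking $F(\xi)=g(\xi_{y'})$ shows that the numbers $\Q[g_xg_y]$, for $x\ne y$ in $Q$, agree up to $\lesssim\mathfrak t(Q)$. Let $Q_-$ and $Q_+$ be the first and the last $\lceil|Q|^{1/2}\rceil$ sites of $Q$. Expanding the square gives $\Q[(g^{Q_-}-g^{Q_+})^2]\lesssim\epsilon^2$.

Let $z\in Q\setminus(Q_-\cup Q_+)$, and let $F$ depend only on the sites in $\Lambda_z\cup\{z\}$, with $|F|\le1$. Average \eqref{swap} over $y\in Q_+$ with $x=z$. Then replace $g^{Q_+}$ by $g^{Q_-}$, which is a function of $\omega|_{\Lambda_z}$. Taking the supremum over $F$ yields
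\[
\Q[\Delta(\pi_z,g^{Q_-})]\lesssim\epsilon,\qquad\text{where }\Delta(\pi,\phi)=\sum_{j\ge0}|\pi(j+1)g(j+1)-\phi\pi(j)|.
\]
We now apply Lemma \ref{one} of the appendix. In $L^1(\Q)$, and up to $\lesssim\epsilon^{1/2}$, the means $\pi_z(\omega)$ of these sites agree, $\pi_z(g)=\Phi(\pi_z(\omega))$, and $H(\pi_z|\nu)=\eta(\pi_z(\omega))$. Finally, $\omega_z-\pi_z(\omega)$ and $g_z-\pi_z(g)$ are martingale differences along the order. Their averages over $Q$ are therefore $\lesssim|Q|^{-1/2}$ in $L^2(\Q)$.
\end{proof}

Partition $\Z^d$ into equal cubes of volume of order $N^{0.1}$. From now on $Q=Q(z)$ is the cube containing $z$. By Cauchy--Schwarz, $\|J_x^\circ-J_y^\circ\|_1\lesssim\mathfrak h_{xy}^{1/2}$. Moreover $\mathfrak t(Q)$ is at most the sum of these norms over the edges of $Q$. Among the cubes meeting $B$, only a fraction $O(N^{-0.9})$ are not contained in $\Lambda$. Lemmas \ref{diss} and \ref{LE} thus give, for any time-dependent order,
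\begin{equation}\label{LEav}
\Q\Big[\iint\one_B\,\mathcal E_z(Q)\Big]\le N^{d+1-c}\qquad\text{whenever }\C\le N^{d+0.1}.
\end{equation}

\begin{lemma}\label{repl}
Let $\phi=\av{g\one_\Lambda}+N^{-0.1}$ and $Y_e=|\nabla_{-e}\phi|/\sqrt\phi$. With probability tending to one, $\G$ holds and
\begin{gather}
\iint\one_B\Big(\big|\av{\eta(\omega^Q)}-\eta(\varrho)\big|+\big|\av{q(\Phi(\omega^Q))}-q(\Phi(\varrho))\big|+|\av g-\Phi(\varrho)|+|\phi-\Phi(\varrho)|\Big)\le N^{d+1-c},\label{two}\\
\sum_e\iint Y_e^2\le N^d\log^2K.\label{fisher}
\end{gather}
\end{lemma}

\begin{proof}
Take $A=\G$. We bound $\Q$-means and then use Markov's inequality.

Let $Q,Q'\subset\Lambda$ be cubes at distance $O(\ell)$. Join corresponding sites by lattice paths. By Lemma \ref{diss}, the space-time average of $\mathfrak t(Q\cup Q')$ is $\lesssim\ell N^{-1/2}$. Apply Lemma \ref{LE} to $Q$, to $Q'$ and to $Q\cup Q'$. It shows that $\omega^Q-\omega^{Q'}$, and hence $\omega^Q-\bar\omega$, is $O(N^{-c})$ on average. Next,
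\begin{equation}\label{mass}
\bar\omega=\overline{\rho_0^N}+\A^*\bar w-\overline{\K w}.
\end{equation}
On $\G$, $w$ varies by $\lesssim\tau$ during a time $\tau$. By \eqref{Kb}, $\bar\omega$ then varies by $\lesssim\tau/\ell+\tau\bar k$, which is $O(N^{-c})$ on average. Together with \eqref{LEav} this proves \eqref{two}.

For \eqref{fisher}, fix $t,z,e$. Put $\hat g=\overline{g\one_\Lambda}$ and $F=\nabla_e\hat g(z)/(\hat g(z)+N^{-0.1})$. Then
\[
\mathcal J:=\Q[F\nabla_e\hat g(z)]=\sum_x\chi(z-x)\sum_\xi\big[J^\circ_{x+e}(\xi)F(\xi+\one_{x+e})-J^\circ_x(\xi)F(\xi+\one_x)\big].
\]
Adding one particle changes $F$ by $\lesssim N^{0.2}\ell^{-d-1}$. After a summation by parts in $x$, replacing both values of $F$ by $F(\xi)$ costs $\lesssim N^{0.2}\ell^{-d-2}\le N^{-1.24}$. Put $\bar{\mathfrak h}=\sum_x\chi(z-x)\mathfrak h_{x,x+e}$. Since $|\nabla_e\hat g|\lesssim1/\ell$, Cauchy--Schwarz gives
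\[
\mathcal J\le C\,\bar{\mathfrak h}^{1/2}(\mathcal J+N^{-1.2})^{1/2}+N^{-1.2}.
\]
Hence $\mathcal J\le C(\bar{\mathfrak h}+N^{-1.2})$. Sum this bound and use Lemma \ref{diss}. Time averaging can only decrease the result, because $x^2/y$ is convex.
\end{proof}

\subsection{Microscopic entropy inequality}
Fix $\delta>0$, small compared with the exponents $c$ obtained so far, and let $S=N^{1-10\delta}$. Let $\mathcal W$ be the set of functions $a:\R\times\Z^d\to[0,1]$ which are $C^1$ in time, are supported in $\{S\le t\le3TN-S,\ \operatorname{dist}(z,B^c)\ge S\}$, and satisfy
\[
|\A^*a|\le N^{-1+40\delta},\qquad|\nabla_ea|\le N^{-1/2+40\delta},\qquad\text{and, if }d=1,\quad|\partial_ta|\le N^{-1+40\delta}.
\]
The operator $\A$ is normal, so $\|\A a\|_2=\|\A^*a\|_2$. Define
\[
\mathcal R(a,k)=\iint\big[ak+(|\partial_ta|-N^{-1+41\delta})^+\big].
\]
The following consequence of Cauchy--Schwarz will be used several times. If $|F|\lesssim1$ and $\iint\one_B|F|\le N^{d+1-c}$, then, for $\delta$ small and with a smaller $c$ on the right,
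\begin{equation}\label{rule}
\iint\big(|\partial_ta|+|\A a|+|\A^*a|+N^{-1+40\delta}a\big)|F|\le N^{d-c}+K^C\mathcal R(a,0).
\end{equation}

\begin{proposition}\label{MEI}
With probability tending to one, every $a\in\mathcal W$ satisfies
\[
\iint\big[\partial_ta\;\eta(\varrho)+\A a\;q(\Phi(\varrho))\big]\ge-N^{d-c}-K^C\mathcal R(a,\bar k).
\]
\end{proposition}

\begin{proof}
Let $\mathcal I(a)=\iint[\partial_ta\,\eta(\omega^Q)+\A a\,q(\Phi(\omega^Q))]$.

\emph{Step 1: a deterministic weight.} Let $a\ge0$ be deterministic and satisfy the conditions defining $\mathcal W$ up to constant factors. Let $A\subset\G$ satisfy $\C\le N^{d+0.1}$. Put $a^\circ=a\one_\Lambda$. At each time, order $\Lambda$ by decreasing value of $a$, breaking ties by a fixed rule. By the chain rule,
\[
\mathcal H(t):=\int_0^\infty H_{\{a^\circ(t)>r\}}(t)\,dr=\sum_za^\circ_z\,\Q[H(\pi_z|\nu)].
\]
This function vanishes at both ends of the time interval. We differentiate it separately on each of the finitely many sets of times on which the order is constant, and apply Lemma \ref{ent} to $\Gamma=\{a^\circ>r\}$.

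If $\nabla_e\one_\Gamma(z)=1$, then $\Gamma\subset\Lambda_z$. If $\nabla_e\one_\Gamma(z)=-1$, then $\Gamma\supset\Lambda_z$. In both cases, replacing $\Gamma$ by $\Lambda_z$ in $\DD_\Gamma(\tilde J_{z,e}|\mu)$ increases the bound. Integrating in $r$ and $t$, we obtain
\[
0\le\iint\Big[\partial_ta^\circ\,\Q[H(\pi_z|\nu)]+\sum_ep(e)\nabla_ea^\circ\;\DD_{\Lambda_z}(\tilde J_{z,e}|\mu)+ak\Big]+\|a\|_\infty\C .
\]
Note that $\DD_{\Lambda_z}(J_z|\mu)=\Q[q(\pi_z(g))]$. To pass from $\tilde J$ to $J$ we use, for $0<\lambda\le\frac12$,
\[
|q(x)-q(y)|\le\tfrac2\lambda\dd(x,y)+C\lambda(1+y^2).
\]
This follows from $q(x)-q(y)=\dd(x,y)+(x-y)\log y$ and from $v(x-y)\le\dd(x,y)+y(e^v-1-v)$ with $v=\pm\lambda\log y$. On edges inside $\Lambda$ we optimize $\lambda$. On the other edges we take $\lambda=\frac12$; each of those that contribute has an endpoint where $k=1$. We then use \eqref{LEav} and \eqref{rule}, in $\Q$-mean, and get
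\begin{equation}\label{step1}
\Q[\mathcal I(a)]\ge-C\|a\|_\infty\C-K^C\|\nabla a\|_\infty\sqrt{\C N^{d+1}}-K^C\mathcal R(a,k)-N^{d-c}.
\end{equation}

\emph{Step 2: exponential bounds.} Let $A$ be the part of $\G$ on which $\mathcal I(a)<-N^{d-c'}-K^C\mathcal R(a,k)$, where $c'>0$ is small. If $\PP(A)\ge e^{-N^{d-0.1}}$, then \eqref{step1} contradicts the definition of $A$. Hence $\PP(A)<e^{-N^{d-0.1}}$.

If $d=1$, then $\gamma_1\|\nabla a\|_\infty\le\|\A^*a\|_\infty$. The same argument then gives $\PP(A)<e^{-N^{1.1}}$ whenever $\|a\|_\infty\le2N^{-0.35}$.

\emph{Step 3: all weights.} For $a\in\mathcal W$, let $a'$ be its image under the adjoint of $\av\cdot$. By convexity, $\mathcal R(a',k)\le\mathcal R(a,\bar k)$. By \eqref{two} and \eqref{rule}, it suffices to bound $\mathcal I(a')$ from below.

The functions $a'$ extend to real arguments, and have bounded derivatives of every order in the variables $(t/\tau,z/\ell)$. We use the Kolmogorov--Tikhomirov estimate \cite{KT}: a bounded subset of $C^r$ on $m$ unit cubes of $\R^{d+1}$ has an $\epsilon$-net for the $C^1$ norm with logarithmic cardinality $O(m\epsilon^{-(d+1)/(r-1)})$. Taking $r$ large, the family $\{a'\}$ has an $N^{-10d}$-net, made of its own elements, with logarithmic cardinality at most $N^{d+1.01}/(\tau\ell^d)$. For $d\ge2$ this is at most $N^{d-0.4}$, and a union bound concludes.

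For $d=1$, let $a''$ be $a'$ mollified at scale $N^{0.6}$ in both variables. Then $|a'-a''|\le N^{-0.35}$. Let $a_*$ be a fixed cutoff, smooth at scale $S$, equal to $1$ on all the supports. Write
\[
a'=a''+(a'-a''+N^{-0.35}a_*)-N^{-0.35}a_* .
\]
The first two terms are non-negative. They belong to families with nets of logarithmic cardinality at most $N^{0.82}$ and $N^{1.08}$ respectively, so the two bounds of Step 2 apply to them. The last term contributes $O(N^{0.7})$ to $\mathcal I$ and to $\mathcal R$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

We bound $s(w-U)$ from below by Jensen's inequality, and from above by Proposition \ref{MEI}. In this section $\Q=\PP(\,\cdot\,|\G)$.

\subsection{The lower bound}

\begin{proposition}\label{lower}
There is $\sigma\ge0$ with $\sum\sigma=o(N^d)$ such that $s(U-\Q[w])\le G\sigma+K^CS$ on $[0,TN]\times B$.
\end{proposition}

\begin{proof}
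Let $w'=\Q[w]^S$ and $\rho'=\Q[\omega]^S$, so that $\B w'=\rho'-\rho_0^N$. Fix any order on $\Lambda$. Jensen's inequality and \eqref{wt} give $s(\partial_tw'-\Phi(\rho'))\ge-\epsilon_z$, where
\[
\epsilon_z=CN^{-0.2}+\frac CS\int_0^{3TN}\Q\big[|\pi_z(g)-\Phi(\pi_z(\omega))|\big]dt .
\]
By \eqref{LEav}, $\sum_B\epsilon_z=o(N^d)$. Put $\sigma=C_0\epsilon$ with $C_0$ large, and $F=s(U-w')-G\sigma$.

Suppose that $F$ has a positive maximum over $[0,TN]\times B$ at a point $(t,z)$ with $t>0$. There $\B F\le0$ and $\partial_tF\ge0$. The second inequality gives $s(\Phi(\rho')-\Phi(\rho^N))\le\epsilon_z$. Now $\Phi'$ is bounded below on $\R_+$ if $s=1$, and on $[0,\rho^\star]$ if $s=-1$. Hence $s(\rho'-\rho^N)\le C\epsilon_z$. But then $\B F=s(\rho^N-\rho')+C_0\epsilon_z>0$, a contradiction. Thus $F\le\max F(0,\cdot)^+\lesssim S$. Finally $|w'-\Q[w]|\lesssim S$.
\end{proof}

\subsection{The upper bound}

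\begin{proposition}\label{upper}
Let $\eps\in(0,1)$. With probability tending to one, there is $\sigma\ge0$ such that $s(w-U)\le G\sigma+K^CS$ on $[0,TN]\times B$ and $\sum\sigma\le C_2\eps N^d$. The constant $C_2$ does not depend on $\eps$.
\end{proposition}

\begin{proof}
We work on the events of Lemma \ref{repl} and Proposition \ref{MEI}, so the argument is deterministic. Constants other than $C_1$ and $C_2$ may depend on $\eps$. Put $b=N^{1-30\delta}$.

\medskip
\emph{Step 1: choice of a scale.} Let $D$ be a large power of $K$, to be fixed in Step 6. The interval $[N^{1-35\delta},N^{1-34\delta}]$ contains at least $c\log N/\log K$ values of $M$ for which the intervals $I_M=[1/(KM),D/M]$ are disjoint. By \eqref{fisher}, one of them satisfies
\begin{equation}\label{band}
\sum_e\iint Y_e^2\,\one\{Y_e^2\in I_M\}\le CN^d\,\frac{\log^3K}{\log N}.
\end{equation}
We fix this $M$. The constants in Steps 2--5 do not depend on $D$.

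Let $\Psi$ be the even probability kernel on $\Z^d$ proportional to
\[
\exp\Big(-\sqrt{1+z_1^2/M^2}-\sqrt{1+|z-z_1\gamma/\gamma_1|^2/M}\Big).
\]
It satisfies $|\A^*\Psi|\le C\Psi/M$ and $|\nabla_e\Psi|\le C\Psi/\sqrt M$. We measure the proximity of destruction sites by
\[
\Pi=G_b\bar k,\qquad\Xi=\Psi*(\Pi+M\bar k).
\]
By \eqref{ksum}, $\sum\Xi\le CN^{d-30\delta}$. Also $\bar k\le2\Pi$, and $\Pi\le C$ if $d=1$.

\medskip
\emph{Step 2: a barrier.} Let $\zeta=U^S$ and $f=s(w^\tau-\zeta)$. Then $\B f=s(\omega^\tau-(\rho^N)^S)$, so $|\B f|\le CK$ and $|f|\le CK\,G\one$.

We use a standard fact from optimal stopping. For $F:B\to\R$, the least $m\ge F^+$ with $\B m\le0$ has the form $m=G\sigma$, where $\sigma\ge0$ is supported in $\{m=F>0\}$. Call $\sigma$ the \emph{charge} of $F$. If $F$ is a supremum of functions $F_t$ attained at each site, then $\sigma\le\sup_t(-\B F_t)^+$. Indeed, at a site of the support, some $F_t$ touches $m$ from below.

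Let $\sigma_0$ be the charge of $\sup_{t\le3S}f(t)$. Then $\sigma_0\lesssim1$ and $G\sigma_0\lesssim S$. By \eqref{Kb} and \eqref{ksum}, $\sum\sigma_0\lesssim SN^{d-1}$. Next put
\[
\sigma_1=C_1\eps+K^2\min(1,N^\delta\Xi),\qquad P(t)=K^2\psi(t)\,G\one .
\]
Here $\psi$ is smooth and non-decreasing, equals $0$ for $t\le TN$ and $1$ for $t\ge2TN$, and has $\psi'\le C/N$. Let $\sigma_2$ be the charge of $\sup_{t\le3TN}(f-P)-G(\sigma_0+\sigma_1)$. Set
\[
\sigma=\sigma_0+\sigma_1+\sigma_2,\qquad W=G\sigma+P-f\ge0 .
\]
Then $\sigma\lesssim1$, $W\lesssim N$ and
\begin{equation}\label{BW}
-\B W=\sigma+K^2\psi+s(\omega^\tau-(\rho^N)^S).
\end{equation}
If $\sigma_2(z)>0$, then $W(t^*,z)=0$ for some $t^*\in[3S,2TN]$.

For $t\le TN$ we have $f\le G\sigma$ and $|s(w-U)-f|\lesssim S$. Moreover $\sum_B(\sigma_0+\sigma_1)\le C_1\eps|B|+o(N^d)$. It remains to prove that
\begin{equation}\label{goal}
\textstyle\sum\sigma_2=o(N^d).
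\end{equation}

\medskip
\emph{Step 3: the weight.} The function $W$ is irregular near the sites of destruction. We correct it by the positive operator $\T F=F+G_b\K F$, which satisfies
\begin{equation}\label{Tid}
\A^*\T F=\one_B\B F+(\T F-F)/b .
\end{equation}
Since $0\le\T W-W\le\T W$, the last term is small wherever $\T W\lesssim M$.

Let $\Upsilon(t,z)\in[0,1]$ be smooth at scale $S$. We require $\Upsilon=0$ if $3S\le t\le2TN$ and $\operatorname{dist}(z,B^c)\ge3S$. We require $\Upsilon=1$ unless $2S\le t\le2TN+S$ and $\operatorname{dist}(z,B^c)\ge2S$. Define
\[
V=\overline{\T W}+N^\delta M\,\Xi+b\Upsilon,\qquad a=e^{-V/M}.
\]
Call $(t,z)$ \emph{active} if $V\le M\log^2N$. At active points, $\Upsilon<1$ and $N^\delta\Xi\le\log^2N$. By \eqref{Tid}, $|\A^*V|\lesssim1+V/M$, so Lemma \ref{grad}(ii) applies to $V$. It also applies to $\T W$. By \eqref{wt} and \eqref{Kb}, $|\K\partial_tf|\lesssim k$. Consequently, up to negligible errors,
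\begin{equation}\label{abounds}
|\nabla_ea|\lesssim a/\sqrt M,\qquad|\A^*a|\lesssim a/M,\qquad|\partial_ta|\lesssim a(1+\Pi)/M .
\end{equation}
All these quantities are negligible at inactive points. After multiplication by a cutoff, which has a negligible effect, $a$ belongs to $\mathcal W$.

Call an error \emph{admissible} if it is at most $o(N^d)+o(1)M^{-1}\iint a$. We claim that
\begin{equation}\label{adm}
\frac{K^C}M\iint a\,(\Pi+M\bar k+N^{-\delta})\quad\text{is admissible for every }C.
\end{equation}
Indeed, \eqref{abounds} gives $a\le2P_na$, up to a negligible error, for $n\le n_0=M/K^{C'}$ with $C'$ large. The kernel of $P_n$ is at most $Cn^{-d/2}$, and is negligible at distance more than $\sqrt n\log N$ from its mean. So the average of these kernels over $n\in[n_0/2,n_0]$ is $\lesssim\Psi$, up to a negligible error. Hence
\[
\sum a(\Pi+M\bar k)\lesssim\sum(\Psi*a)(\Pi+M\bar k)=\sum a\,\Xi\lesssim N^{-\delta}\sum a,
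\]
again up to negligible errors. This proves \eqref{adm}. In particular $K^C\mathcal R(a,\bar k)$ is admissible.

\medskip
\emph{Step 4: relative entropies.} Put
\[
\phi_0=b^{-1}G_b\overline{\partial_t\zeta}\in[0,\Phi(\rho^\star)],\qquad r_i=R(\phi_0)+i\eps\quad(i=1,2).
\]
We have $|\B\partial_t\zeta|\le C/S$, so \eqref{Kb} gives
\[
|\overline{\partial_t\zeta}-\phi_0|=|G_b\A^*\overline{\partial_t\zeta}|\le C(b/S+\Pi).
\]
By Jensen's inequality, $s\big(R(\overline{\partial_t\zeta})-\overline{(\rho^N)^S}\big)\ge0$. Also $\T\partial_tP\ge0$. Combine these facts with \eqref{wt}, \eqref{BW} and \eqref{Tid}. The second term of $\sigma_1$ dominates $|\A^*(N^\delta M\Xi)|$ at active points. We obtain there
\begin{align}
-\partial_tV&\le s(\av g-\phi_0)+K^C(\Pi+N^{-\delta}),\label{Vt}\\
-\A^*V&\ge s(\varrho-r_i)+(C_1-2)\eps+\bar\sigma_2-K^C(\Pi+N^{-\delta}).\label{Vx}
\end{align}

Let $\eta(\rho|r)=\eta(\rho)-\eta(r)-\eta'(r)(\rho-r)$. With $\phi$ as in Lemma \ref{repl}, put
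\[
\tilde\eta=\sum_{i=1}^2\eta(\varrho|r_i)\ge0,\qquad\tilde q=\sum_{i=1}^2\dd(\phi,\Phi(r_i))\ge c(1+\phi).
\]
The last inequality holds because $r_2-r_1=\eps$. We claim that
\begin{equation}\label{rel}
\iint\big[\partial_ta\,\tilde\eta+\A a\,\tilde q\big]\ge-\text{(admissible error)}.
\end{equation}
By \eqref{wt}, \eqref{two} and \eqref{rule}, we may freely interchange $\phi$, $\av g$, $\partial_t\av w$ and $\Phi(\varrho)$ in this integral. The $i$-th pair then differs from $(\eta(\varrho),q(\Phi(\varrho)))$ by
\[
(v\varrho+v',\ v\,\partial_t\av w+v''),
\]
where $v,v',v''$ are smooth functions of $\phi_0$. By Lemma \ref{grad}(i), each of them has first differences $\lesssim b^{-1/2}$, and its images under $\partial_t$, $\A$ and $\A^*$ are $\lesssim1/b$. The terms $v'$ and $v''$ thus contribute $\lesssim b^{-1}\iint a$, after summation by parts. By \eqref{mass} and \eqref{Kb},
\[
|\partial_t\varrho-\A^*\partial_t\av w|\lesssim\bar k.
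\]
Testing this against $av$ shows that the terms in $v$ contribute $\lesssim\iint a(\bar k+(Mb)^{-1/2})$. All these errors are admissible by \eqref{adm}, so \eqref{rel} follows from Proposition \ref{MEI}.

\medskip
\emph{Step 5: the main term.} Let $\Lambda_r(x)=\log(\Phi(x)/\Phi(r))$. Then $\eta(\rho|r)=\int_r^\rho\Lambda_r$ and $\dd(\Phi(\rho),\Phi(r))=\int_r^\rho\Phi'\Lambda_r$. Since $s\Phi'$ and $\Lambda_r$ are non-decreasing,
\begin{multline}\label{cheb}
s\big[(\Phi(\rho)-\Phi(r))\,\eta(\rho|r)-(\rho-r)\,\dd(\Phi(\rho),\Phi(r))\big]\\
=-\frac s2\int_r^\rho\!\!\int_r^\rho(\Phi'(x)-\Phi'(y))(\Lambda_r(x)-\Lambda_r(y))\,dx\,dy\le0 .
\end{multline}
We replace $\phi_0$ by $\Phi(r_i)$ in \eqref{Vt}. If $s=-1$, this only increases the right-hand side. If $s=1$, it costs at most $2a_0\eps$, and in that case $\eta(\rho|r)\le\dd(\Phi(\rho),\Phi(r))/\Phi'(0)$. Choose $C_1=3+2a_0/\Phi'(0)$. Then \eqref{Vt}, \eqref{Vx} and \eqref{cheb}, together with \eqref{two}, \eqref{rule} and \eqref{adm}, give
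\begin{equation}\label{maint}
\iint\frac aM\big[-\partial_tV\,\tilde\eta+\A^*V\,\tilde q\big]\le-\iint\frac aM(\eps+\bar\sigma_2)\tilde q+\text{(admissible error)}.
\end{equation}

Next, summation by parts gives
\[
\sum\A a\,\tilde q=-\sum\A^*a\,\tilde q-\sum_ep(e)\sum\nabla_{-e}a\,\nabla_{-e}\tilde q .
\]
At active points $|\nabla V|/M\to0$. Since $e^x-1-x\ge\frac14(e^x-1)^2$ for small $x$,
\[
-\A^*a\le\frac aM\A^*V-\frac14\sum_ep(e)\frac{(\nabla_{-e}a)^2}a .
\]
Inserting this and \eqref{maint} into \eqref{rel}, we get
\begin{equation}\label{key}
\iint\frac aM(\eps+\bar\sigma_2)\tilde q\le\sum_ep(e)\iint\Big[|\nabla_{-e}a||\nabla_{-e}\tilde q|-\frac{\tilde q(\nabla_{-e}a)^2}{4a}\Big]+\text{(admissible error)}.
\end{equation}

\medskip
\emph{Step 6: the transverse term.} We have $N^{-0.1}\le\phi\le CK$ and $|\nabla\phi|\lesssim1/\ell$. Hence
\[
|\nabla_{-e}\tilde q|\le C\log K\sqrt{\tilde q}\,Y_e+K^Cb^{-1/2}.
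\]
The last term produces an admissible error, by \eqref{abounds}. What remains of the bracket in \eqref{key} has two upper bounds. Completing the square gives $Ca\,Y_e^2\log^2K$, and \eqref{abounds} gives $K^CM^{-1/2}Y_e$. We distinguish three cases.
\begin{itemize}
\item Where $Y_e^2<1/(KM)$, the first bound is $o(a/M)$.
\item Where $Y_e^2\in I_M$, the first bound has integral $O(N^d\log^5K/\log N)=o(N^d)$, by \eqref{band}.
\item Where $Y_e^2>D/M$, the second bound is at most $K^CD^{-1/2}Y_e^2$. By \eqref{fisher}, its integral is $o(N^d)$ once $D$ is a large enough power of $K$.
\end{itemize}
The right-hand side of \eqref{key} is therefore admissible. Since $\tilde q\ge c$, we conclude that
\begin{equation}\label{concl}
\frac1M\iint a\,\tilde q\,(1+\bar\sigma_2)=o(N^d).
\end{equation}
In particular, every admissible error is $o(N^d)$.

\medskip
\emph{Step 7: contact points.} Call $z\in B$ \emph{good} if
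\[
\operatorname{dist}(z,B^c)\ge4S,\qquad\Xi(z)\le N^{-\delta},\qquad G_bk(z)\le N^{\delta-1}b,\qquad G_Sk(z)\le N^{\delta-1}S.
\]
By Markov's inequality, at most $CN^{d-\delta}$ sites are not good. Since $\sigma_2\lesssim1$, their contribution to \eqref{goal} is $o(N^d)$.

Let $z$ be good with $\sigma_2(z)>0$, and consider a time $t^*$ at which $W(z)=0$. We first show that $\T W(z)\le M$. Let $F=S^{-1}G_SW$, so that $F-W=G_S\A^*W$. Since $\A^*W=\one_B\B W+\K W$, we get from \eqref{Kb}
\[
W\le F+K^CS\ \text{ everywhere},\qquad F(z)\lesssim S+N\,G_Sk(z)\lesssim N^{1-9\delta}.
\]
By Lemma \ref{grad}(i), $|\nabla F|\lesssim N/\sqrt S$ and $|\A^*F|\lesssim N/S$. Let $n\le b\log^2N$, and let $y$ be within distance $C\sqrt b\log^2N$ of $z-n\gamma$. Then
\[
|F(y)-P_nF(z)|\lesssim N\sqrt{b/S},\qquad|P_nF(z)-F(z)|\lesssim Nb/S.
\]
Thus $W(y)\lesssim N^{1-9\delta}$ for all such $y$. These sites carry all but a negligible part of $G_b(z,\cdot)$. By \eqref{Kb},
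\[
\T W(z)=G_b\K W(z)\lesssim N^{1-9\delta}G_bk(z)+1\lesssim N^{1-38\delta},
\]
which is less than $M$.

Since $\ell\ll\sqrt M$ by a power of $N$, Lemma \ref{grad}(ii) now gives $V(t^*,z')\le CM$ whenever $|z'-z|\le\ell$. So $a(t^*,z')\ge c$, while $a(0,z')$ is negligible. By \eqref{Vt}, $\partial_ta\le M^{-1}a(C\tilde q+K^C\Pi)$ up to a negligible error. Integrating in time yields
\[
c\le\frac1M\int a\,(C\tilde q+K^C\Pi)(t,z')\,dt .
\]
Multiply by $\chi(z'-z)\sigma_2(z)$, and sum over $z'$ and over the good sites $z$. By \eqref{concl} and \eqref{adm}, the right-hand side becomes $o(N^d)$. This proves \eqref{goal}.
\end{proof}

\subsection{Conclusion}
Let $\lambda=\kappa+1/N$ on $B$. For $\sigma\ge0$, \eqref{Kb} and the bound on the column sums of $G$ give $\sum\lambda G\sigma\le C\sum\sigma$.

Suppose that $F\le G\sigma+K^CS$ and $|\B F|\lesssim1$. From $(1+\kappa)F=\sum_ep(e)F(\cdot-e)-\B F$ we get $\kappa F^+\le\kappa G\sigma+K^{C'}Sk$. Hence
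\[
\textstyle\sum\lambda F^+\le C\sum\sigma+o(N^d).
\]
Apply this to $F=s(w-U)(TN)$. On $\G$ we have $\sum\lambda|F|\le C\sum(\omega+\rho^N)\le CN^d$. Proposition \ref{upper} therefore gives $\Q[\sum\lambda F^+]=o(N^d)$. Applied to $-\Q[F]$, the same bound and Proposition \ref{lower} give $\Q[\sum\lambda F]\ge-o(N^d)$. Together these yield $\Q[\sum\lambda|F|]=o(N^d)$.

If $H$ is smooth and $H_N=H(\cdot/N)$, then at time $TN$
\[
\Big|\sum H_N(\omega-\rho^N)\Big|=\Big|\sum(\A-\kappa)H_N\,(w-U)\Big|\le C\sum\lambda|F| .
\]
Continuous $H$ follow by uniform approximation, since the total mass is $O(N^d)$. This proves Theorem \ref{main}.\qed

\section{The case of a hyperplane}\label{s5}

The field in Theorem \ref{plane} satisfies (H2). It therefore suffices to identify the limit of \eqref{scheme}, which we do by the usual arguments for monotone schemes \cite{CM}.

By Kru\v zkov's doubling of variables \cite{Kr}, two entropy solutions satisfy
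\[
\partial_t|\rho-\rho'|+\gamma\cdot\nabla|\Phi(\rho)-\Phi(\rho')|\le0
\]
away from the hyperplane. Because $\theta\le1$, the inequality also holds across it. This gives uniqueness and local $L^1$ contraction. It also bounds the local integrals of $|\Phi(\rho)-\Phi(\rho')|$ over the sets $\{u_1=x\}$, uniformly in $x$, by the local $L^1$ distance of the initial data. So the trace condition passes to limits. The scheme is also a contraction, with finite speed of propagation by the proof of Lemma \ref{box}. We may therefore assume that $\rho_0$ is smooth, compactly supported, and zero near the hyperplane.

Initially, $\|\partial_t\rho^N\|_1$ and $\|\nabla_{e_i}\rho^N\|_1$ for $i\ge2$ are $O(N^{d-1})$. Contraction and translation invariance extend these bounds to all times. The rate of mass loss $\|\kappa\Phi(\rho^N)\|_1$ is at most $\|\partial_t\rho^N\|_1$. Hence the part of $\A^*\Phi(\rho^N)$ coming from the directions $\pm e_1$ has norm $O(N^{d-1})$. This norm is at least $\gamma_1\|\nabla_{e_1}\Phi(\rho^N)\|_1$. Since $\Phi'$ is bounded below on $[0,\rho^\star]$, the rescaled solutions are bounded in $BV$ and Lipschitz in time with values in $L^1$.

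Let $\rho$ be a limit point. It is $BV$, so it has strong traces. Away from the hyperplane, $\partial_t|\rho^N-r|\le\A^*|\Phi(\rho^N)-\Phi(r)|$. This gives the first condition of Definition \ref{def}.

Let $h_N(z)$ be the probability that a walk with generator $\A-\kappa$ started at $z$ is never killed. The time a free walk started on the hyperplane spends there is exponential with mean $1/\gamma_1$. Hence
\[
h_N(z)=\theta_N:=\frac{\gamma_1}{\gamma_1+\alpha N^\beta}\qquad\text{for }z_1\le0.
\]
As $z_1\to\infty$, $h_N\to1$ geometrically, uniformly in $N$. Also $(\A-\kappa)h_N=0$ and $\theta_N\to\theta$. Test \eqref{scheme} against $h_N(z)\varphi(t/N,z/N)$, with $\varphi$ smooth and compactly supported in $\{t>0\}$. The terms involving $\nabla h_N$ are of lower order. In the limit,
\[
\int_0^\infty\!\!\int\big(\theta\one_{\{u_1<0\}}+\one_{\{u_1>0\}}\big)\big(\rho\,\partial_t\varphi+\Phi(\rho)\,\gamma\cdot\nabla\varphi\big)\,du\,dt=0 .
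\]
This says that $\phi_+=\theta\phi_-$, and Theorem \ref{plane} follows.\qed

\appendix

\section{A one-site estimate}

\begin{lemma}\label{one}
Let $\pi,\pi'$ be probabilities on $\{0,\dots,K\}$ and let $\phi\ge0$. Put $\Delta=\Delta(\pi,\phi)$ and $\Delta'=\Delta(\pi',\phi)$. Then
\[
|\pi(\omega)-\pi'(\omega)|\lesssim\Delta+\Delta',\qquad|\pi(g)-\Phi(\pi(\omega))|\lesssim\Delta,\qquad|H(\pi|\nu)-\eta(\pi(\omega))|\lesssim\Delta^{1/2}.
\]
\end{lemma}

\begin{proof}
The left-hand sides are $\lesssim1$, so we may assume $\Delta,\Delta'\le K^{-C}$ with $C$ large. Since $|\pi(g)-\phi|\le\Delta$ and $\pi(g)\le g(K)$, (H1) gives $\phi<g(2K)$. Consequently $\bar\nu_\phi(j+1)\le(1-\frac1{4K})\bar\nu_\phi(j)$ for $j\ge4K$.

Let $j_*$ be the smallest mode of $\bar\nu_\phi$. If $j$ lies between $j_*$ and $i$, then $\bar\nu_\phi(i)\le C\bar\nu_\phi(j)$. Indeed, $\bar\nu_\phi$ is unimodal when $\phi\ge g(j_0)$. Otherwise it decreases from $j_0$ on, and at most $j_0$ bounded factors are involved. We use here that $j_*\ge1$ forces $\phi\ge\min_{j\ge1}g(j)$.

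Write $\pi(j+1)g(j+1)=\phi\pi(j)+\epsilon_j$, where $\sum|\epsilon_j|=\Delta$, and solve this recursion outward from $j_*$. With $c_*=\pi(j_*)/\bar\nu_\phi(j_*)$, we obtain $|\pi(j)-c_*\bar\nu_\phi(j)|\le C\Delta$ for all $j$. Since $\pi(4K)=0$, the geometric decay gives
\[
c_*\bar\nu_\phi(j)\le C\Delta\big(1-\tfrac1{4K}\big)^{j-4K}\qquad(j\ge4K).
\]
Summing over $j$ shows that $|c_*-1|\lesssim\Delta$. Therefore
\[
\sum_j(1+j)^2|\pi(j)-\bar\nu_\phi(j)|\lesssim\Delta,\qquad\sum_j|\pi(j)-\bar\nu_\phi(j)|^{1/2}\lesssim\Delta^{1/2}.
\]
The same holds for $\pi'$. The three claims follow, because $\Phi$ is Lipschitz, $|\log\nu(j)|\le C(1+j)^2$, and both $x\log x$ on $[0,1]$ and $\eta$ on $[0,K+1]$ are $\frac12$-H\"older with constants $\lesssim1$.
\end{proof}

\section{A non-attractive example}\label{appB}

The rate \eqref{example} corresponds to $Z(\phi)=\exp(\phi+h\phi^2/2)$, as one sees from $Z'=(1+h\phi)Z$. Thus $R(\phi)=\phi+h\phi^2$, and $\Phi$ is concave.

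Put $d_j=g(j+1)-g(j)$ and $\lambda_j=hg(j)/(1+hg(j))$. Then $d_j=1-\lambda_j-\lambda_jd_{j-1}$ and $d_0=1$, so $|d_j|\le1$. The recursion \eqref{example} now gives $g(j)\sim\sqrt{j/h}$. Let $s_j=1/(1+2hg(j))$. We have
\[
d_j-s_j=-\lambda_j(d_{j-1}-s_j),\qquad|s_j-s_{j-1}|\le C|d_{j-1}|/j.
\]
Hence $|d_j-s_j|\le(1-cj^{-1/2})|d_{j-1}-s_{j-1}|+Cj^{-3/2}$ for large $j$, and so $d_j=s_j+O(1/j)$. Since $s_j$ is of order $j^{-1/2}$, the rate is eventually increasing, and (H1) holds.

\begin{thebibliography}{99}
\bibitem{An} E.~D. Andjel. Invariant measures for the zero range process. \emph{Ann. Probab.} 10:525--547, 1982.
\bibitem{Ba} C.~Bahadoran. Hydrodynamics and hydrostatics for a class of asymmetric particle systems with open boundaries. \emph{Comm. Math. Phys.} 310:1--24, 2012.
\bibitem{CC} G.~Cao and G.-Q.~G. Chen. Minimal entropy conditions for scalar conservation laws with general convex fluxes. arXiv:2212.11430, 2022.
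\bibitem{CM} M.~G. Crandall and A.~Majda. Monotone difference approximations for scalar conservation laws. \emph{Math. Comp.} 34:1--21, 1980.
\bibitem{DOW} C.~De~Lellis, F.~Otto, and M.~Westdickenberg. Minimal entropy conditions for Burgers equation. \emph{Quart. Appl. Math.} 62:687--700, 2004.
\bibitem{ESZ} C.~Erignoux, M.~Simon, and L.~Zhao. Asymmetric attractive zero-range processes with particle destruction at the origin. arXiv:2109.04133, 2021.
\bibitem{Fr} J.~Fritz. Entropy pairs and compensated compactness for weakly asymmetric systems. \emph{Adv. Stud. Pure Math.} 39:143--171, 2004.
\bibitem{FT} J.~Fritz and B.~T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. \emph{Comm. Math. Phys.} 249:1--27, 2004.
\bibitem{KL} C.~Kipnis and C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem{KT} A.~N. Kolmogorov and V.~M. Tikhomirov. $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces. \emph{Uspekhi Mat. Nauk} 14(2):3--86, 1959.
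\bibitem{Ko} E.~Kosygina. The behavior of the specific entropy in the hydrodynamic scaling limit. \emph{Ann. Probab.} 29:1086--1110, 2001.
\bibitem{Kr} S.~N. Kru\v zkov. First order quasilinear equations in several independent variables. \emph{Math. USSR Sb.} 10:217--243, 1970.
\bibitem{La} C.~Landim. Hydrodynamical limit for space inhomogeneous one-dimensional totally asymmetric zero-range processes. \emph{Ann. Probab.} 24:599--638, 1996.
\bibitem{Pa} E.~Yu. Panov. Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy. \emph{Math. Notes} 55:517--525, 1994.
\bibitem{Re} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140:417--448, 1991.
\bibitem{SSS} E.~Saada, F.~Sau, and A.~Shapira. Hydrodynamic limit of the directed exclusion process. arXiv:2604.08154, 2026.
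\bibitem{Va} S.~R.~S. Varadhan. Large deviations for the asymmetric simple exclusion process. \emph{Adv. Stud. Pure Math.} 39:1--27, 2004.
\bibitem{Ya} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22:63--80, 1991.
\end{thebibliography}

\end{document}
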